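# Perfect Verifiable Secret Sharing with Quadratic Communication through Trusted Evaluations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider perfectly secure verifiable secret sharing (VSS) among $n$ parties, of which $t<n/3$ are malicious. Classical protocols settle disputes by broadcasting up to $\Theta(n^2)$ field elements, which has cubic cost over point-to-point channels. We reduce the total worst-case cost to $O(n^2)$ field elements, that is, $O(n^2\log n)$ bits, with no broadcast channel, setup or error probability. Sharing $m$ secrets costs $O(mn+n^2)$ field elements. Each party first collects the competing claims about its data. One evaluation, at a point where these claims differ, then eliminates the false claims of most parties at once. For $n=3t+1$, we prove that $\Omega(n^2)$ private messages are necessary even if broadcast is free. This determines the communication complexity of perfect VSS at optimal resilience up to a logarithmic factor.

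## I. Introduction

Consider a dealer who deposits a secret with $n$ parties, some of which are malicious. An honest dealer's secret must stay hidden until it is opened, and a malicious dealer must be bound to a single value. This task, verifiable secret sharing [1], underlies secure multiparty computation [2] and randomized Byzantine agreement [3]. It can be solved with perfect security against $t$ malicious parties exactly when $t<n/3$; see the survey [4].

The number of rounds needed for perfect VSS is well understood [5], [6]. Much less is known about its communication. The classical protocol [2], [3] sends $O(n^2)$ field elements privately and, under attack, broadcasts $\Theta(n^2)$ more. Delivering these broadcasts to all parties takes $\Omega(n^3)$ field elements. Later works amortize the cost over many secrets, by eliminating parties [7], [8] or by packing and batching [9], [10]. All of them keep an additive term that is at least cubic. The broadcast can be shortened to nearly linear length if an error probability is tolerated [11].

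For Byzantine agreement, in contrast, the quadratic lower bound of [12] is attained without error [13], [14]. This raises the question whether perfect VSS is inherently more expensive than agreement. To our knowledge, no subcubic protocol was known at optimal resilience, and no quadratic lower bound was known in the usual model with a broadcast channel.

Our starting point is a result on a different problem. In gradient coding, Hofmeister, Maßny, Yaakobi and Bitar [15] tolerate more malicious workers than error correction allows. Their main node lets the workers make competing claims, locates one coordinate on which the claims differ, and obtains a trusted value for that coordinate alone. A vote ensures that each trusted value eliminates a whole group of liars.

In this work, we use this idea to answer the question above. Two obstacles arise in VSS. There are $n$ receivers, each with its own competing claims, and nobody is trusted. We replace the binary search of [15] by one evaluation point that serves all receivers. The dealer supplies the evaluation, and a vote makes it trustworthy. The dealer can thereby fix an $n\times n$ table, of which each party learns its own row and column, at constant cost per entry. A constant number of such tables replaces all long broadcasts. Our converse uses a symmetrization attack in the sense of [15], combined with the isolation of a party that has few contacts, as in [12].

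Several ingredients have appeared before. Side information or feedback is used to prune a decoding list in [16]–[18]. Random fingerprints verify coded data in [19], and list decoding is used for error-free agreement in [20]. A dealer-chosen set of mutually consistent parties recalls the stars of [21], and we find such sets by the container argument of Kleitman and Winston [22]. Forwarding evidence along an expander appears in [23], and letting one party moderate the broadcasts of others appears in [24]. Our outer sharing protocol follows [2] and its packed variant [9]. The new parts are the posting protocol, its use to collect complaints and open shares, and the lower bound.

*Organization.* Section II describes the setting, and Section III gives an example. Section IV states the results. Section V contains the definitions and cited tools. We prove the lower bound in Section VI and construct the scheme in Section VII. Sections VIII and IX discuss the results and conclude.

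## II. Problem Setting

*Notation.* Let $[n]=\{1,\dots,n\}$. Fix a finite field $\mathbb F$ with $|\mathbb F|>n$ and distinct nonzero points $\alpha_1,\dots,\alpha_n\in\mathbb F$. A polynomial $P(x,y)$ has *degree $(a,b)$* if its degree is at most $a$ in $x$ and at most $b$ in $y$. Its *row* $i$ is $P(\alpha_i,y)$, its *column* $j$ is $P(x,\alpha_j)$, and its *cell* $(i,j)$ is $P(\alpha_i,\alpha_j)$.

The parties $1,\dots,n$, one of which is the dealer, communicate in synchronous rounds over private authenticated channels. Each uses finitely many private coins. An unbounded adversary controls a fixed set of at most $t$ parties, where $1\le t<n/3$. In each round it may read the messages addressed to these parties before choosing theirs.

A missing or malformed message is replaced by a default value, unless the protocol explicitly allows silence. A party that sends to everyone also sends to itself. We count the communication of the honest parties during sharing, in the worst case over coins and adversaries.

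## III. Motivating Example

Carol wants to learn a line $r(y)$ over $\mathbb F_{11}$. Five friends know its values at $1,\dots,5$, and two of them may lie. She hears the following.

| Point | 1 | 2 | 3 | 4 | 5 |
|---|---|---|---|---|---|
| Claimed value | 1 | 2 | 3 | 5 | 7 |

Either $r(y)=y$ and the last two friends lie, or $r(y)=2y-3$ and the first two lie. No decoder can tell these cases apart. However, the two candidates differ at every point $\beta\ne3$. One trusted value $r(\beta)$ settles the matter and exposes both liars. For higher degrees, it matters that $\beta$ is chosen after the claims are made. Otherwise, the liars could pick a false polynomial that takes the right value at $\beta$.

Now suppose that $n$ players are in Carol's position, each wanting one row of a polynomial $P(x,y)$ held by Dan. Over a large enough field, one point $\beta$ separates the candidates of every player. The values they need form the single polynomial $P(x,\beta)$, which Dan announces to all.

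Dan can cheat in two ways. First, he can announce a false polynomial. The players who can already vouch for their rows therefore vote on the announcement. Second, he can choose a point that is useless to a third of the players, whose protests would look like those of liars. Each player therefore entrusts her candidates to a few neighbors, who vote on her behalf. Dan cannot win this vote without helping most of the players, and these can then repair the rows of the others.

## IV. Main Results

*a) Lower bound on the communication.* The first result holds for arbitrary, possibly nonlinear, schemes.

**Theorem 1.** Let $n=3t+1$. Every perfect VSS scheme with at least two possible secrets has an execution in which all parties follow the protocol and at least $t^2/8$ private messages are sent during sharing. This holds even with free and unlimited use of a broadcast channel.

*b) A scheme with quadratic communication.* The second result uses only point-to-point channels.

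**Theorem 2.** For all $t<n/3$ and $m\ge1$, there is a perfect VSS scheme for $m$ secrets in $\mathbb F$ whose sharing phase sends
$$O\big((mn+n^2)\log|\mathbb F|\big)$$
bits. The honest parties obtain consistent Shamir shares of degree at most $t$, even if the dealer is malicious. The scheme takes $O(n)$ rounds and time polynomial in $n$, $m$ and $|\mathbb F|$.

For $m\ge n$, the cost is within a constant factor of the total length of the shares. For $m=1$, choosing $|\mathbb F|\le2n$ gives the following.

**Corollary 1.** For $n=3t+1$, the optimal cost of sharing one bit with perfect security lies between $\Omega(n^2)$ and $O(n^2\log n)$ bits, with or without a broadcast channel.

*c) Verifiable dispersal.* Without the secrecy requirement, the overhead for long inputs is constant.

**Corollary 2.** For $t<n/3$, a dealer can deterministically disperse an $L$-bit file with $O(L+n^2\log n)$ bits. Either all honest parties reject, or their data fix one file that any party can retrieve at the same cost. An honest dealer is accepted, and its file is the one retrieved.

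## V. Verifiable Sharing and Posting

**Definition 1 (Perfect VSS).** A perfect VSS scheme has a sharing phase and a reconstruction phase. It satisfies the following against every adversary.

- **Correctness.** If the dealer is honest, all honest parties reconstruct its secret with probability one.
- **Commitment.** After sharing, the views of the honest parties determine a value that all of them reconstruct with probability one.
- **Privacy.** If the dealer is honest, the distribution of the adversary's view during sharing does not depend on the secret.

Our main building block gives up privacy.

**Definition 2 (Posting).** Let $0\le a,b<n$ be public. A protocol *posts* the dealer's polynomial $Q$ of degree $(a,b)$ if the honest parties either all reject or all accept, and the following hold.

- If they accept, there is one polynomial $Q^*$ of degree $(a,b)$ such that every honest party $i$ outputs row $i$ and column $i$ of $Q^*$.
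- If the dealer is honest, they accept and $Q^*=Q$.

We use four published results.

**Fact 1 (Agreement [13], [14]).** For $t<n/3$, deterministic Byzantine agreement on $L$-bit inputs takes $O(nL+n^2\log n)$ bits and $O(n)$ rounds. All honest parties output the same value, which equals their input if their inputs coincide.

The dealer *broadcasts* a string by sending it to everyone, after which the parties run agreement on it. Also note that if a binary agreement outputs 1, then some honest party had input 1.

**Fact 2 (Bivariate testing [25]).** Let $\mathcal X,\mathcal Y\subseteq\mathbb F$ be nonempty. Let $r_x$ for $x\in\mathcal X$ and $c_y$ for $y\in\mathcal Y$ be polynomials of degree at most $d$. Suppose that $r_x(y)\ne c_y(x)$ on less than a $\delta^2$ fraction of $\mathcal X\times\mathcal Y$, where
$$2\left(\delta+\frac d{|\mathcal X|}+\frac d{|\mathcal Y|}\right)<1.$$
Then some $P$ of degree $(d,d)$ satisfies $P(x,y)=c_y(x)$ on all but at most a $2\delta^2$ fraction of $\mathcal X\times\mathcal Y$.

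**Fact 3 (List decoding [26]).** Given values at up to $n$ distinct points, one can find in polynomial time all polynomials of degree at most $d$ that agree with more than $\sqrt{dn}$ of them.

**Fact 4 (Expanders [27, Ch. 21]).** There is a constant $\Delta$ such that, for every $n$, one can construct in polynomial time a $\Delta$-regular multigraph on $[n]$ whose nontrivial eigenvalues have absolute value at most $\Delta/4$. By the expander mixing lemma, sets $\mathcal A,\mathcal B$ with no edge between them satisfy $|\mathcal A||\mathcal B|\le n^2/16$.

## VI. Fundamental Limits of Perfect VSS Schemes

In this section, $n=3t+1$ and a broadcast channel is available. A *fault-free execution* is a run of the sharing phase, for some secret and some coins, in which everyone follows the protocol. A party's *view* consists of its input, its coins, its incoming private messages and all broadcasts.

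We call the parties other than the dealer *receivers*. Two distinct receivers are *contacts* if a private message passes between them in either direction. A receiver's view determines its contacts.

### A. Symmetrization Attack

**Lemma 1.** Let $E_0,E_1$ be fault-free executions with secrets $s_0\ne s_1$. Let $\mathcal C$ be a set of $t$ receivers whose views are the same in both. Then every receiver $i\notin\mathcal C$ has a contact outside $\mathcal C$ in $E_0$ or in $E_1$.

*Proof.* Suppose that $i$ has no such contact. Split the other $2t-1$ receivers outside $\mathcal C$ into sets $\mathcal B_1$ and $\mathcal B_2$ of sizes $t-1$ and $t$. The broadcasts in $E_0$ and $E_1$ coincide, because $\mathcal C$ sees them.

The adversary corrupts the dealer and $\mathcal B_1$. During sharing, $\mathcal B_1$ follows the protocol with its coins from $E_1$. The dealer makes the common broadcasts, sends to $i$ as in $E_0$, and sends to everyone else as in $E_1$.

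With positive probability, $i$ draws its coins from $E_0$ and the other honest parties draw theirs from $E_1$. In that case, induction over the rounds shows that $i$ has its view from $E_0$ and every other receiver has its view from $E_1$. Indeed, the broadcasts and the messages between $i$ and $\mathcal C$ are the same in both executions, and $i$ exchanges nothing with $\mathcal B_1\cup\mathcal B_2$ in either. Call this execution $E'$, and let $s^*$ be its committed value.

Consider two runs of the reconstruction phase. In each, all parties follow the protocol, starting from their views in the executions shown below.

| | Dealer | $\mathcal B_1$ | $i$ | $\mathcal B_2$ | $\mathcal C$ |
|---|---|---|---|---|---|
| Case 1 | $E_1$ | $E_1$ | $E_0$ | $E_1$ | common |
| Case 2 | $E_0$ | $E_0$ | $E_0$ | $E_1$ | common |

The adversary can continue $E'$ in either way, so $\mathcal C$ outputs $s^*$ in both cases. Case 1 also continues $E_1$ with only $i$ malicious, so correctness gives $s^*=s_1$. Case 2 also continues $E_0$ with only $\mathcal B_2$ malicious, so $s^*=s_0$. This is a contradiction. ∎

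### B. Limits on Communication

The communication pattern may depend on the coins. We therefore need one execution in which many parties have many contacts.

*Proof of Theorem 1.* Fix a set $\mathcal I$ of $\lceil t/2\rceil$ receivers. Over all secrets and coins, choose a fault-free execution $E_1$ that maximizes the number of contact pairs meeting $\mathcal I$.

Suppose that some $i\in\mathcal I$ has at most $t/2$ contacts in $E_1$. Then there is a set $\mathcal C\not\ni i$ of $t$ receivers that contains these contacts and $\mathcal I\setminus\{i\}$. Apply privacy to the adversary that corrupts $\mathcal C$ and follows the protocol. This gives a fault-free execution $E_0$ with a different secret in which $\mathcal C$ has the same views.

Every contact pair of $E_1$ that meets $\mathcal I$ also meets $\mathcal C$, so it is a contact pair of $E_0$. By Lemma 1, party $i$ has an additional contact outside $\mathcal C$ in $E_0$. This contradicts the choice of $E_1$.

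Hence every member of $\mathcal I$ has more than $t/2$ contacts in $E_1$. There are at least $\frac12|\mathcal I|\cdot\frac t2\ge t^2/8$ contact pairs, and each exchanges a message. ∎

## VII. Construction and Analysis of a Perfect VSS Scheme

We first post polynomials of low degree, which is where the trusted evaluation is used. We then extend posting to all degrees and build the sharing protocol on it.

### A. Special case: posting a polynomial of low degree

Let $d=\lfloor n/200\rfloor$. Fix a graph as in Fact 4. Fix also an extension field $\mathbb K$ of $\mathbb F$, of constant degree, with $|\mathbb K|>\Delta n^2$. A point $\beta\in\mathbb K$ *separates* a set of polynomials if their values at $\beta$ are distinct.

To *decode* values received from the parties means to find the polynomial of degree at most $d$ that agrees with at least $5n/12$ of them. Here the value from party $k$ is placed at $\alpha_k$.

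**Lemma 2.** Suppose that at most $n/4$ honest parties are silent, and that the other honest parties send values of one polynomial of degree at most $d$. Then decoding returns this polynomial.

*Proof.* It agrees with at least $n-t-n/4>5n/12$ values. Any other polynomial of degree at most $d$ agrees with at most $t+d<5n/12$. ∎

**Protocol Disperse.** The dealer holds $P$ of degree $(d,d)$.

1. *Dealing.* The dealer sends each party $i$ the row $r_i(y)=P(\alpha_i,y)$ and the column $c_i(x)=P(x,\alpha_i)$.

2. *Claims.* Each party $j$ sends $c_j(\alpha_i)$ to each party $i$. Party $i$ computes the set $\mathcal N_i$ of parties $j$ whose value differs from $r_i(\alpha_j)$. It also computes the list $\mathcal L_i$ of all polynomials of degree at most $d$ that agree with at least $n/6$ received values.

3. *Entrusting.* Party $i$ sends $\mathcal L_i$ to its neighbors in the graph. A list with more than six entries is treated as empty. Each party $k$ sends the dealer $\mathcal N_k$ and the at most $\Delta$ lists it received.

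4. *Evaluation.* The dealer chooses $\beta\in\mathbb K$ that separates every forwarded list. It chooses sets $\mathcal S_1,\dots,\mathcal S_4\subseteq[n]$ by Lemma 3 below. It broadcasts these sets, $\beta$, and the $d+1$ coefficients of $h(x)=P(x,\beta)$. The parties reject if some set has fewer than $n-t$ elements.

5. *Vote.* Party $k$ *approves* if $\beta$ separates each list it received. It is a *witness for* $\mathcal S_e$ if
$$|\mathcal N_k\cap\mathcal S_e|\le n/27\qquad\text{and}\qquad r_k(\beta)=h(\alpha_k).$$
It sends these five bits to everyone. The parties then run a binary agreement. A party has input 1 exactly if it counts at least $n-t$ approvals and, for some $e$, at least $t+n/30$ witnesses for $\mathcal S_e$. They accept if the output is 1 and reject otherwise.

6. *Elimination.* If exactly one $r\in\mathcal L_i$ satisfies $r(\beta)=h(\alpha_i)$, party $i$ sends $r(\alpha_j)$ to each party $j$. Otherwise it is silent. Party $j$ decodes these values to obtain its output column.

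7. *Repair.* Each party $j$ sends the value of its output column at $\alpha_i$ to party $i$. Party $i$ decodes these values to obtain its output row.

Every honest list has at most six entries, since seven polynomials would together cover at least $7n/6-21d>n$ positions. Thus at most $n\Delta\binom62d<|\mathbb K|$ points fail to separate some forwarded list, and the dealer can find $\beta$.

The dealer cannot tell who lied in a reported conflict. The next lemma shows that four guesses are nevertheless enough.

**Lemma 3.** From the reported sets $\mathcal N_k$, an honest dealer can compute in polynomial time four sets of size at least $n-t$ with the following property. For one of them, say $\mathcal S_e$, at least $t+n/30$ honest parties $k$ satisfy $|\mathcal N_k\cap\mathcal S_e|\le n/27$.

*Proof.* For $\mathcal S\subseteq[n]$, let
$$\mathcal B(\mathcal S)=\{k:|\mathcal N_k\cap\mathcal S|>n/27\}.$$
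Call $\mathcal S$ *plausible* if it is the complement of a union of at most eight reported sets, $|\mathcal S|\ge n-t$, and $|\mathcal B(\mathcal S)|\le t$. The dealer can list all $O(n^8)$ plausible sets.

We first show that some plausible $\mathcal S^*$ has no honest party in $\mathcal B(\mathcal S^*)$. Since the dealer is honest, $\mathcal N_k$ contains only malicious parties whenever $k$ is honest. Start from $\mathcal S=[n]$. While an honest $k$ lies in $\mathcal B(\mathcal S)$, remove $\mathcal N_k$ from $\mathcal S$. Each step removes more than $n/27$ malicious parties and no honest party. So the process ends after at most eight steps, with the required set.

The dealer now selects greedily. It adds a plausible set $\mathcal S$ whenever
$$|\mathcal B(\mathcal S_e)\setminus\mathcal B(\mathcal S)|>3n/10$$
holds for every $\mathcal S_e$ selected so far. Suppose it selected five sets. Then $\mathcal B(\mathcal S_1),\dots,\mathcal B(\mathcal S_4)$ would each have more than $3n/10$ elements. Any two of them would share fewer than $n/3-3n/10=n/30$. Their union would have more than $12n/10-6n/30=n$ elements, which is impossible. So it selects at most four sets, and it repeats one if necessary.

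At termination, $\mathcal S^*$ cannot be added. Hence $|\mathcal B(\mathcal S_e)\setminus\mathcal B(\mathcal S^*)|\le3n/10$ for some $e$. This difference contains all honest members of $\mathcal B(\mathcal S_e)$. Therefore at least $n-t-3n/10>t+n/30$ honest parties lie outside $\mathcal B(\mathcal S_e)$. ∎

**Lemma 4.** Disperse posts a polynomial of degree $(d,d)$ with $O(n^2\log|\mathbb F|)$ bits.

*Proof.* The honest parties agree on acceptance by Fact 1. Call a polynomial $P^*$ of degree $(d,d)$ *certified* if $P^*(x,\beta)=h(x)$ and $P^*(\alpha_i,y)\in\mathcal L_i$ for every honest $i$.

*An honest dealer is accepted, and $P$ is certified.* Every honest party approves, because it forwarded its lists. Lemma 3 supplies $t+n/30$ honest witnesses for one set. Thus all honest parties have input 1 in the agreement. Row $i$ of $P$ agrees with the values from all honest parties, so it lies in $\mathcal L_i$.

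*If the dealer is accepted, a certified polynomial exists.* Some honest party had input 1. Hence, for some $e$, the set $\mathcal R$ of honest witnesses for $\mathcal S_e$ has size at least $n/30$. The set $\mathcal C$ of honest members of $\mathcal S_e$ has size at least $n-2t>n/3$.

For each $i\in\mathcal R$, at most $n/27$ parties $j\in\mathcal C$ have $r_i(\alpha_j)\ne c_j(\alpha_i)$. So rows and columns disagree on less than $1/9$ of $\mathcal R\times\mathcal C$. Fact 2 applies with $\delta=1/3$, since
$$2\left(\frac13+\frac{30}{200}+\frac3{200}\right)<1.$$
It gives a polynomial $P^*$ of degree $(d,d)$ that differs from the columns $c_j$ on at most $2/9$ of this grid.

A column $c_j\ne P^*(x,\alpha_j)$ differs from $P^*$ on more than half of $\mathcal R$, because $d<|\mathcal R|/2$. Thus the set
$$\mathcal C^*=\{j\in\mathcal C:c_j=P^*(x,\alpha_j)\}$$
has size at least $5|\mathcal C|/9>5n/27>n/6$. The values sent by $\mathcal C^*$ in Step 2 place $P^*(\alpha_i,y)$ in every honest list $\mathcal L_i$.

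For $i\in\mathcal R$, the row $r_i$ agrees with $P^*(\alpha_i,y)$ on $\mathcal C^*\setminus\mathcal N_i$. This set has more than $4n/27>d$ elements, so the two polynomials are equal. Consequently,
$$h(\alpha_i)=r_i(\beta)=P^*(\alpha_i,\beta)\qquad\text{for all }i\in\mathcal R.$$
Since $|\mathcal R|>d$, we get $h=P^*(x,\beta)$, and $P^*$ is certified.

*If the dealer is accepted and $P^*$ is certified, the outputs belong to $P^*$.* Row $i$ of $P^*$ passes the test in Step 6. So every honest party either sends values of this row or is silent.

Acceptance implies that the set $\mathcal A$ of honest approving parties has size at least $n-2t>n/3$. If an honest party has a neighbor in $\mathcal A$, then $\beta$ separates its list, and it is not silent. By Fact 4, fewer than $3n/16<n/4$ parties have no such neighbor. Lemma 2 now gives every honest party its column of $P^*$ in Step 6 and its row in Step 7.

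*Cost.* Outside the broadcast and the agreement, the dealer sends $O(n^2)$ field elements and bits, and every other party sends $O(n)$. The broadcast has length $O(n\log|\mathbb F|)$. By Fact 1, the total is $O(n^2\log|\mathbb F|)$ bits. ∎

### B. General case: posting, complaints and sharing

**Lemma 5.** For all $0\le a,b<n$, a polynomial of degree $(a,b)$ can be posted deterministically with $O(n^2\log|\mathbb F|)$ bits.

*Proof.* Since $200(d+1)>n$, the dealer can write
$$Q(x,y)=\sum_{0\le u,v<200}x^{u(d+1)}y^{v(d+1)}P_{uv}(x,y),$$
with each $P_{uv}$ of degree $(d,d)$. It runs Disperse on each $P_{uv}$. The parties reject if any run is rejected.

Otherwise, let $P^*_{uv}$ be the posted polynomials. Obtain $Q_v$ from $\sum_ux^{u(d+1)}P^*_{uv}$ by deleting the monomials of $x$-degree above $a$. Obtain $Q^*$ from $\sum_vy^{v(d+1)}Q_v$ by deleting those of $y$-degree above $b$. Then $Q^*$ has degree $(a,b)$, and $Q^*=Q$ for an honest dealer.

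From its columns, party $k$ computes $Q_v(x,\alpha_k)$. For each $v$, it sends $Q_v(\alpha_i,\alpha_k)$ to party $i$. By Lemma 2, party $i$ decodes $Q_v(\alpha_i,y)$, which has degree at most $d$. From these polynomials it assembles row $i$ of $Q^*$. The two deletions commute, so the columns of the same $Q^*$ are delivered symmetrically. This adds $O(1)$ field elements per pair of parties. ∎

Next, the parties must agree on who complains about the dealer. A separate broadcast for each party would have cubic cost. Instead, the dealer announces the set of complaining parties and proves that it has omitted no honest one.

**Protocol Collect.**

1. Each complaining party notifies everyone. Party $j$ reports to the dealer the set $\mathcal M_j$ of parties that notified it.

2. The dealer sets $\mathcal J_i=\{j:i\in\mathcal M_j\}$ and broadcasts $\mathcal U=\{i:|\mathcal J_i|>t\}$. It posts the polynomial $Z$ of degree $(n-1,t-1)$ whose rows in $\mathcal U$ are zero and which satisfies
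$$1+yZ(\alpha_i,y)=\prod_{j\in\mathcal J_i}(1-y/\alpha_j)\qquad\text{for }i\notin\mathcal U.$$

3. Party $j$ checks on its column that $1+\alpha_jZ(\alpha_i,\alpha_j)=0$ for all $i\in\mathcal M_j\setminus\mathcal U$. If so, it sends an approval to everyone. The parties run a binary agreement, with input 1 exactly upon at least $n-t$ approvals. They output $\mathcal U$ if the posting was accepted and the agreement outputs 1. Otherwise they reject.

**Lemma 6.** If Collect outputs $\mathcal U$, then $\mathcal U$ contains every honest complaining party. An honest dealer is never rejected, and its set $\mathcal U$ contains no other honest party. The cost is $O(n^2\log|\mathbb F|)$ bits.

*Proof.* If the parties accept, at least $n-2t\ge t+1$ honest parties approved. Suppose that an honest complaining party $i$ is missing from $\mathcal U$, and let $Z^*$ be the posted polynomial. Then $1+yZ^*(\alpha_i,y)$ has $t+1$ roots, degree at most $t$, and constant term 1. This is impossible.

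With an honest dealer, all honest parties approve. An honest party that does not complain is reported by at most $t$ parties, so it is not in $\mathcal U$. The cost follows from Lemma 5 and Fact 1. ∎

We now share $n-2t$ secrets at once. Let $a=n-t-1$. For $\mathcal U\subseteq[n]$ with $|\mathcal U|\le t$, put
$$\pi_{\mathcal U}(x,y)=\prod_{i\in\mathcal U}(x-\alpha_i)(y-\alpha_i).$$
For $F$ of degree $(a,t)$, let $F\bmod\pi_{\mathcal U}$ be the remainder on division by $\pi_{\mathcal U}$. This is the unique polynomial congruent to $F$ with no monomial divisible by $(xy)^{|\mathcal U|}$, and it has degree $(a,t)$. It depends only on the rows and columns of $F$ indexed by $\mathcal U$, because two polynomials that agree on these differ by a multiple of $\pi_{\mathcal U}$.

**Protocol Share.** The parties reject if a subprotocol rejects or if any set $\mathcal U_\rho$ below has more than $t$ elements. Upon rejection, all shares are zero.

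1. The dealer picks $F=\sum_{k=0}^{a}x^kF_k(y)$ of degree $(a,t)$ uniformly, subject to $F_t(0),\dots,F_a(0)$ being the secrets. It sends party $i$ the row $f_i$ and the column $g_i$ of $F$.

2. For each cell $(i,j)$, parties $i$ and $j$ exchange their values $f_i(\alpha_j)$ and $g_j(\alpha_i)$. Each party reports to the dealer the cells of its own row and column in which it saw a mismatch.

3. The dealer posts the polynomial $W$ of degree $(n-1,n-1)$ that equals $F$ on the reported cells and is zero on all other cells. A party complains if a value it holds for a cell it reported differs from $W$. Collect yields a set $\mathcal U_1$.

4. Put $\mathcal U_0=\emptyset$ and $Q_0=0$. For $\rho=1,2,3$, do the following.
   - The dealer posts $R_\rho$ of degree $(a-|\mathcal U_{\rho-1}|,\;t-|\mathcal U_{\rho-1}|)$. Each party computes its row and column of
   $$Q_\rho=Q_{\rho-1}+\pi_{\mathcal U_{\rho-1}}R_\rho.\tag{1}$$
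   An honest dealer chooses $R_\rho$ so that $Q_\rho=F\bmod\pi_{\mathcal U_\rho}$.
   - Party $k$ complains if $f_k(\alpha_j)\ne Q_\rho(\alpha_k,\alpha_j)$ or $g_k(\alpha_j)\ne Q_\rho(\alpha_j,\alpha_k)$ for some $j\in\mathcal U_\rho$. The output of Collect is added to $\mathcal U_\rho$ to form $\mathcal U_{\rho+1}$.

5. The final column of party $j$ is $Q_2(x,\alpha_j)$ if $j\in\mathcal U_2$, and $g_j$ otherwise. Its shares are the coefficients of $x^t,\dots,x^a$ in this column.

The honest choice of $R_\rho$ exists. Since $\mathcal U_{\rho-1}\subseteq\mathcal U_\rho$, the two consecutive remainders are congruent modulo $\pi_{\mathcal U_{\rho-1}}$, and both have degree $(a,t)$.

### C. Properties of the scheme

*Proof of Theorem 2.* We first consider one run of Share.

*Honest dealer.* No subprotocol rejects, and every value that an honest party compares in Steps 3 and 4 equals the corresponding cell of $F$. So no honest party complains. By Lemma 6, each $\mathcal U_\rho$ contains only malicious parties. The dealer is accepted, and each honest party $j$ outputs $F_t(\alpha_j),\dots,F_a(\alpha_j)$.

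*Arbitrary dealer.* We show that the final columns of the honest parties belong to one polynomial $F^*$ of degree $(a,t)$. After a rejection, take $F^*=0$. Otherwise, let $\mathcal H$ be the set of honest parties and put $\mathcal G_\rho=\mathcal H\setminus\mathcal U_\rho$. Then
$$\mathcal G_1\supseteq\dots\supseteq\mathcal G_4,\qquad|\mathcal G_4|\ge t+1,\qquad|\mathcal H|\ge a+1.$$
By Lemma 6, members of $\mathcal G_\rho$ did not complain in the first $\rho$ runs of Collect.

Suppose that honest parties $i,j$ disagree on cell $(i,j)$. Both report it and read the same value of $W$, so at least one complains. Hence $f_i(\alpha_j)=g_j(\alpha_i)$ for all $i,j\in\mathcal G_1$.

For $i\in\mathcal H$, let $\hat f_i=f_i$ if $i\in\mathcal G_1$, and let $\hat f_i=Q_1(\alpha_i,y)$ otherwise. Members of $\mathcal G_2$ did not complain about $Q_1$, so
$$\hat f_i(\alpha_j)=g_j(\alpha_i)\qquad\text{for all }i\in\mathcal H,\ j\in\mathcal G_2.\tag{2}$$
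Let $F^*$ be the polynomial of degree $(a,t)$ that interpolates the columns of $t+1$ members of $\mathcal G_2$. By (2), each $\hat f_i$ agrees with row $i$ of $F^*$ at $t+1$ points and thus equals it. By (2) again, each $g_j$ with $j\in\mathcal G_2$ agrees with column $j$ of $F^*$ at $a+1$ points and thus equals it.

It remains to treat $j\in\mathcal U_2$. We show that $Q_2(\alpha_i,\alpha_j)=F^*(\alpha_i,\alpha_j)$ for every $i\in\mathcal H$.

- Let $i\in\mathcal G_3$. Party $i$ did not complain about $Q_2$, so $Q_2(\alpha_i,\alpha_j)=f_i(\alpha_j)=F^*(\alpha_i,\alpha_j)$.
- Let $i\in\mathcal U_3$. No $k\in\mathcal G_4$ complained about $Q_3$, so $Q_3(\alpha_i,\alpha_k)=g_k(\alpha_i)=F^*(\alpha_i,\alpha_k)$ for at least $t+1$ values of $k$. Thus $Q_3$ and $F^*$ have the same row $i$. By (1), $Q_2$ and $Q_3$ have the same column $j$, which gives the claim.

These are at least $a+1$ agreements, so $Q_2(x,\alpha_j)=F^*(x,\alpha_j)$.

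Write $F^*=\sum_kx^kF^*_k(y)$. The honest parties hold Shamir shares of $F^*_t(0),\dots,F^*_a(0)$. To reconstruct a secret, all parties send their shares to everyone. Since $n\ge3t+1$, Reed–Solomon decoding corrects the at most $t$ false shares. This proves correctness and commitment.

*Privacy.* Let the dealer be honest, let $\mathcal T$ be the malicious set, and fix the adversary's coins. Suppose that $F$ and $F'$ have the same rows and columns on $\mathcal T$. We claim that the two executions differ only in the Step 1 messages to honest parties and in the Step 2 exchanges between honest parties. The claim follows by induction over the rounds from four observations.

- A value sent to a member of $\mathcal T$ in Step 2 lies in that member's row or column.
- Two honest parties never see a mismatch with each other. So the reports and $W$ depend only on the adversary's messages and on the rows and columns of $\mathcal T$.
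- Honest parties never complain, and $\mathcal U_\rho\subseteq\mathcal T$. So $Q_\rho$ and $R_\rho$ are determined by these sets and by the rows and columns of $\mathcal T$.
- Posting and Collect are deterministic, and their only private inputs are the posted polynomials and the complaint bits.

The adversary's view is therefore a function of $(f_i,g_i)_{i\in\mathcal T}$. Choose $\mathcal T'\supseteq\mathcal T$ of size $t$. Adding $\pi_{\mathcal T'}(x,y)\,q(x)$ to $F$, with $\deg q\le a-t$, preserves these rows and columns and the degree bound. It changes $F(x,0)$ by $\pi_{\mathcal T'}(x,0)\,q(x)$. Since $\pi_{\mathcal T'}(x,0)$ has degree exactly $t$, a suitable $q$ produces any prescribed change in the coefficients of $x^t,\dots,x^a$. This translation is a bijection between the dealer's choices for any two tuples of secrets. Hence the view has the same distribution for both.

*Cost.* Share makes four postings and four calls to Collect. It sends $O(n^2)$ further field elements and bits. By Lemmas 5 and 6, it costs $O(n^2\log|\mathbb F|)$ bits.

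For $m$ secrets, run $\lceil m/(n-2t)\rceil\le3m/n+1$ copies in parallel with independent polynomials. The arguments above apply to all copies jointly, and the stated cost follows. There are constantly many sequential steps, each taking $O(n)$ rounds by Fact 1. The running time is polynomial by Lemma 3 and Facts 3 and 4. ∎

*Proof of Corollary 2.* Take $n<|\mathbb F|\le2n$. Write the file as the coefficients of $O(1+L/(n^2\log n))$ polynomials of degree $(d,d)$. Run Disperse on each, and reject if any run is rejected. To retrieve the file, a party collects all rows and decodes each coefficient of $y$ by Lemma 2. Lemma 4 gives the cost and the guarantees. ∎

## VIII. Discussion

The classical protocol makes every party read the resolution of every dispute, although each party needs only one row and one column of it. Posting removes this waste. The difficulty is that a malicious dealer can neglect about a third of the parties and still be accepted. The neglected parties then face more errors than a decoder can correct. As in [15], a trusted value at a point of disagreement closes the gap. Here the same point serves most parties, so the trusted information has length $O(n)$ and can be broadcast at quadratic cost.

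Apart from the agreements, the scheme has constantly many rounds. If a broadcast channel is available, each agreement on a vote can be replaced by broadcasting the votes themselves. Sharing $n-2t$ secrets then takes constantly many rounds and $O(n)$ broadcast field elements, compared with $O(n^2)$ in [9]. Theorem 1 shows that the private communication must remain quadratic in this model too.

The results have three limitations. First, a factor of $\log n$ separates the two bounds in Corollary 1, and the lower bound concerns the worst case over the coins rather than the expectation. Second, the constants and the exponent of the dealer's search in Lemma 3 are large, so the gain is asymptotic. Third, the scheme serves one dealer. Running it for all $n$ dealers still has cubic cost, so it does not by itself remove the additive cubic term in general secure computation [7], [8].

## IX. Conclusion

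We determined the communication complexity of perfect VSS at optimal resilience up to a logarithmic factor. A secret can be shared with $O(n^2)$ field elements over point-to-point channels, and $\Omega(n^2)$ messages are needed even when broadcast is free. The construction resolves competing claims by one publicly verified evaluation, and it also yields error-free dispersal with constant overhead. It remains open to close the logarithmic gap, to serve $n$ dealers at nearly quadratic total cost, and to extend the method to asynchronous networks.
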